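\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\germ}{\operatorname{germ}}
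\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Mp}{\operatorname{Mp}}

\begin{document}

\title[Rigid meromorphic cocycles in five or more variables]{Rigid meromorphic cocycles for quadratic forms in five or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F75; Secondary 11F27, 11F85}

\begin{abstract}
For a rational quadratic space of signature $(r,s)$ with $r\geq s$ and $r+s\geq 5$, we show that every Kudla--Millson divisor of degree zero has a multiple which is the divisor of a rigid meromorphic cocycle. This answers a question of Gehrmann and Sprehe in these dimensions.
\end{abstract}

\maketitle

\section{Existence of \texorpdfstring{$p$}{p}-adic Borcherds products}

We work in the setting of Darmon, Gehrmann, and Lipnowski \cite{DGL}. Let $(V,q)$ be a non-degenerate quadratic space over $\Q$ of signature $(r,s)$ with $r\geq 1$, and write $\langle\cdot,\cdot\rangle$ for its bilinear form. We assume that $n=r+s\geq 5$. Let $p$ be an odd prime such that $V_p=V\otimes\Q_p$ contains a self-dual lattice $\Lambda$. Put $G=\SO(V)$, and let $\Gamma\subset G(\Q)\cap G(\R)^0$ be a $p$-arithmetic congruence subgroup. We write $\A^p$ for the finite adeles away from $p$, and $S(\cdot)$ for spaces of locally constant functions with compact support.

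The rigid analytic space $X_p$ consists of the isotropic lines $[\xi]$ in $V\otimes \C_p$ which are not orthogonal to any non-zero isotropic vector of $V_p$. We always take $\xi$ primitive in $\Lambda\otimes\mathcal{O}_{\C_p}$. Then $X_p$ is exhausted by the affinoids
\begin{gather*}
X_p^{\leq j}=\{[\xi]\mathrel{:}\; \ord_p\langle w,\xi\rangle\leq j \text{ for all primitive isotropic } w\in\Lambda\}.
\end{gather*}
For $v\in V$ with $q(v)>0$, the equation $\langle v,\xi\rangle=0$ defines a prime divisor $\Delta_{v,p}$ on $X_p$, which determines the line $\Q v$. Let $\Div$ be the group of locally finite sums of such divisors, and let $\calM^\times$ be the group of rigid meromorphic functions on $X_p$ over $\Q_p$ with divisor in $\Div$.

Let $X_\infty$ be the space of negative definite $s$-planes in $V\otimes\R$, and fix an orientation of its tautological bundle. Orthogonal projection of $v$ defines a section $\sigma_v$ of this bundle. For $q(v)>0$ its zero locus $\Delta_{v,\infty}$ is a cooriented submanifold of codimension $s$. Choose a free resolution $F_\bullet$ of $\Z$ over $\Z[\Gamma]$ and an equivariant map of resolutions from $F_\bullet$ to the smooth singular chains of $X_\infty$. By general position we may assume that the chains coming from $F_j$ with $j<s$ avoid all $\Delta_{v,\infty}$. For $m\in\Q_{>0}$ and a $\Gamma$-invariant function $\Phi\in S(V(\A^p),\Z)$, the cocycle
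\begin{gather}
\label{eq:KM}
F_s\to \Div,\qquad c\mapsto \sum_{v\in V,\; q(v)=m}\Phi(v)\,(\Delta_{v,\infty}\cdot c)\,\Delta_{v,p}
\end{gather}
defines a class $D_{m,\Phi}\in H^s(\Gamma,\Div)$, see \cite[Section 2.4]{DGL}. Finite sums of these classes are called \emph{Kudla--Millson divisors}. For $r\geq 2$ they include the classes of single $\Gamma$-orbits, see Remark~\ref{rem:orbits}. A \emph{rigid meromorphic cocycle} is a class in $H^s(\Gamma,\calM^\times)$ whose divisor is a Kudla--Millson divisor.

For $r\geq s$ these cocycles have values at special points, which are conjectured in \cite{DGL} to be algebraic. This extends the real quadratic singular moduli of Darmon and Vonk \cite{DV}, which belong to dimension $3$. However, the cocycles have been known to exist only in special signatures. In \cite{DGL} they are constructed as $p$-adic Borcherds products in signatures $(n,0)$, $(3,1)$, and $(4,1)$, subject to linear conditions coming from modular forms of weight $n/2$. Sprehe \cite{Sp} proved modularity of the generating series of Kudla--Millson divisors for the norm form of an indefinite quaternion algebra, and Gehrmann \cite{Ge} treated an algebraic analogue which involves no $p$-adic limit. Gehrmann and Sprehe \cite{GS} ask whether, for $r\geq s$, the group of rigid meromorphic cocycles has infinite rank under mild conditions on $\Gamma$. They prove this for anisotropic spaces of dimension $4$ which are split at $p$.

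We show that for $n\geq 5$ there is at most one obstruction. Let $s$ be even. For $\varphi\in S(V(\A_f))$ denote by $E(\varphi)$ the holomorphic Siegel Eisenstein series of weight $n/2$ attached to $\varphi$, with constant term $\varphi(0)$. Its Fourier coefficients are rational if $\varphi$ is $\Q$-valued, see \cite{BK}. Let $e_k(m,\Phi)$ be the $m$-th coefficient of $E(\one_{p^{-k}\Lambda}\otimes\Phi)$. We define the \emph{degree}
\begin{gather}
\label{eq:deg}
d(m,\Phi)=\frac{p^{n-2}e_k(m,\Phi)-e_{k+1}(m,\Phi)}{p^{n-2}-1}\in\Q,
\end{gather}
where $k$ is any integer with $p^{2k}m\in\Z_p$. By Lemma~\ref{lem:eis} it does not depend on $k$. For odd $s$ we put $d(m,\Phi)=0$.

\begin{theorem}
\label{thm:main}
Let $D=\sum_i D_{m_i,\Phi_i}$ be a Kudla--Millson divisor with $\sum_i d(m_i,\Phi_i)=0$.
\begin{enumerate}
\item[(i)] A positive multiple of $D$ is the divisor of a class in $H^s(\Gamma,\calM^\times/\Q_p^\times)$.
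\item[(ii)] If $r\geq s$, a positive multiple of $D$ is the divisor of a class in $H^s(\Gamma,\calM^\times)$.
\end{enumerate}
\end{theorem}

Thus cusp forms impose no condition, and for odd $s$ there is no condition at all. Put
\begin{gather*}
\CH(\Gamma)=\big(H^s(\Gamma,\Div)/\dv H^s(\Gamma,\calM^\times)\big)\otimes\Q .
\end{gather*}

\begin{corollary}
\label{cor:modular}
Assume that $r\geq s$. If $s$ is odd, all Kudla--Millson divisors vanish in $\CH(\Gamma)$. If $s$ is even, there is a class $\eta\in\CH(\Gamma)$ such that $[D_{m,\Phi}]=d(m,\Phi)\,\eta$ for all $m$ and $\Phi$, and
\begin{gather*}
\Phi(0)\,\eta+\sum_{m\in\Z_{(p)},\; m>0}[D_{m,\Phi}]\,e^{2\pi i m\tau}
\end{gather*}
is the product of $\eta$ and an Eisenstein series of weight $n/2$.
\end{corollary}

\begin{corollary}
\label{cor:rank}
Assume that $r\geq s$. If $s$ is odd, assume in addition that some $\Gamma$-invariant $\Phi\in S(V(\A^p),\Z)$ is not an even function. Then the group of rigid meromorphic cocycles for $\Gamma$ has infinite rank.
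\end{corollary}

The additional assumption holds if $\Gamma$ stabilizes a coset $\beta+L$ of a $\Z[1/p]$-lattice with $2\beta\notin L$, hence for all sufficiently small $\Gamma$. If it fails, then all cocycles \eqref{eq:KM} vanish, because
\begin{gather}
\label{eq:sign}
\Delta_{-v,\infty}\cdot c=(-1)^s\,\Delta_{v,\infty}\cdot c.
\end{gather}

As in \cite{DGL}, we obtain the cocycles from infinite products of the linear forms $\langle v,\xi\rangle$, and we control convergence by counting vectors in $p$-adic balls. The following notions allow us to do so in any cohomological degree.

Let $\calD$ be the group of functions $\mu$ from $\{v\in V: q(v)>0\}$ to $\Z$ such that $q(\supp\mu)$ is finite and every compact subset of $V_p$ contains only finitely many points of $\supp\mu$. We view $\mu$ as a measure, writing $\mu(\varphi)=\sum_v\mu(v)\varphi(v)$ for $\varphi\in S(V_p)$, and we put $\dv\mu=\sum_v\mu(v)\Delta_{v,p}$. The ring $R=\Z[t,t^{-1}]$ acts by
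\begin{gather*}
(t\varphi)(v)=\varphi(pv),\qquad (t\mu)(\varphi)=\mu(t\varphi).
\end{gather*}
Note that $\dv(t\mu)=\dv\mu$. Replacing $\Delta_{v,p}$ by the Dirac measure $\delta_v$ in \eqref{eq:KM}, we get a class $\mu_{m,\Phi}\in H^s(\Gamma,\calD)$ with divisor $D_{m,\Phi}$.

Let $C=\{w\in V_p: q(w)=0\}$ be the isotropic cone including its vertex, and let $W$ be the $R$-module of $\Z_p^\times$-invariant functions in $S(C,\Z)$. Let $\calG$ be the group of germs at $k=+\infty$ of integer sequences $(a_k)_k$, on which $t$ acts by $(a_k)_k\mapsto(a_{k+1})_k$. A function in $S(V_p)$ that vanishes on $C$ vanishes wherever $|q|_p$ is small enough. Hence we may define a $\Gamma$-equivariant $R$-linear map
\begin{gather*}
\germ:\calD\to\Hom_R(W,\calG),\qquad \germ(\mu)(\varphi)=\big(\mu(t^k\tilde\varphi)\big)_k,
\end{gather*}
where $\tilde\varphi\in S(V_p,\Z)$ is any extension of $\varphi$. We denote its kernel by $\calD_0$. It induces an $R$-bilinear pairing $(\cdot,\cdot):H^s(\Gamma,\calD)\times H_s(\Gamma,W)\to\calG$.

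\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\mu=\sum_i\mu_{m_i,\Phi_i}$. By Proposition~\ref{prop:finite} below, $H_s(\Gamma,W)$ is annihilated by a polynomial $(t-1)^aP(t)$ with $P\in\Z[t]$ and $P(1)>0$. For $z\in H_s(\Gamma,W)$ the class $P(t)z$ is therefore annihilated by $(t-1)^a$. Proposition~\ref{prop:pairing} and the assumption on the degree give
\begin{gather*}
(P(t)\mu,z)=(\mu,P(t)z)=0.
\end{gather*}
By Corollary~\ref{cor:torsion}, there is an $N>0$ such that $NP(t)\mu$ maps to zero in $H^s(\Gamma,\Hom_R(W,\calG))$. The map $\germ$ is surjective by Proposition~\ref{prop:onto}, so $NP(t)\mu$ comes from $H^s(\Gamma,\calD_0)$. Proposition~\ref{prop:product} now yields a class in $H^s(\Gamma,\calM^\times/\Q_p^\times)$ with divisor $\dv(NP(t)\mu)=NP(1)D$. This proves~(i). Assertion (ii) is deduced from (i) in Proposition~\ref{prop:constants}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:modular} and \ref{cor:rank}]
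By the theorem, the linear map which sends a formal sum of pairs $(m,\Phi)$ to its class in $\CH(\Gamma)$ factors through $d$. This gives the vanishing for odd $s$, and the class $\eta$ for even $s$. Taking $k=0$ in \eqref{eq:deg}, we see that the generating series equals $\eta\cdot E(\varphi\otimes\Phi)$ with
\begin{gather*}
\varphi=(p^{n-2}-1)^{-1}\big(p^{n-2}\one_\Lambda-\one_{\{v\in p^{-1}\Lambda\,:\, q(v)\in\Z_p\}}\big).
\end{gather*}
The group of Kudla--Millson divisors has infinite rank by Proposition~\ref{prop:flats}, while its image in $\CH(\Gamma)$ has rank at most one. This implies Corollary~\ref{cor:rank}.
\end{proof}

\begin{remark}
The assumption $n\geq 5$ is essential in Lemma~\ref{lem:cusp}. In weights $3/2$ and $2$, cusp forms which are Steinberg at $p$ do contribute to the eigenvalue $t=1$. We do not prove that the degree condition is necessary, and we make no claim about the algebraicity of special values.
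\end{remark}

\section{Convergence of products with vanishing germ}

For $\mu\in\calD$ the sum $\dv\mu$ is indeed locally finite. In fact, fix $j$. If $v\in\supp\mu$ and $p^kv$ is primitive in $\Lambda$ with $k$ large, then $p^kv$ is congruent to an isotropic vector modulo $p^{j+1}\Lambda$, and so $\Delta_{v,p}$ does not meet $X_p^{\leq j}$.

\begin{proposition}
\label{prop:onto}
The $R$-module $W$ is free, and $\germ:\calD\to\Hom_R(W,\calG)$ is surjective.
\end{proposition}

\begin{proof}
Let $I\subset W$ be the subgroup of functions supported on $\Lambda\smallsetminus p\Lambda$. It is the group of locally constant $\Z$-valued functions on the profinite set of isotropic lines in $V_p$. Hence it has a $\Z$-basis $\varphi_0,\varphi_1,\dots$ with $\varphi_0=(1-t^{-1})\one_\Lambda$. These functions form an $R$-basis of $W^0=\{\varphi\in W:\varphi(0)=0\}$. Since $W=\Z\one_\Lambda\oplus W^0$, the functions $\one_\Lambda,\varphi_1,\varphi_2,\dots$ generate $W$. Multiplying a relation among them by $1-t^{-1}$, we see that they form a basis.

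Now prescribe sequences $(a_k)_k$ and $(b_{i,k})_k$ as the images of $\one_\Lambda$ and of $\varphi_i$ for $i\geq1$. Define $\nu_k\in\Hom(I,\Z)$ by $\nu_k(\varphi_0)=a_k-a_{k-1}$ and $\nu_k(\varphi_i)=b_{i,k}$. Fix $v_0\in V\cap\Lambda$ with $m=q(v_0)>0$. For $k\geq 1$ consider the finitely many disjoint sets $B=\Z_p^\times w+p^k\Lambda$, where $w\in\Lambda$ is primitive and isotropic. There is an isotropic $w'\in\Lambda$ with $\langle w,w'\rangle=1$, and $w+mp^{2k}w'\in B$ has norm $mp^{2k}$. By weak approximation on the quadric $q=m$, we find $v_{k,B}\in V$ with $q(v_{k,B})=m$ and $p^kv_{k,B}\in B$. The measure
\begin{gather*}
\mu=a_0\,\delta_{v_0}+\sum_{k\geq1}\sum_B\nu_k(\one_{B\cap C})\,\delta_{v_{k,B}}
\end{gather*}
belongs to $\calD$. It satisfies $\mu(t^k\one_\Lambda)=a_k$ for $k\geq0$, and $\mu(t^k\tilde\varphi_i)=b_{i,k}$ for fixed $i$ and large $k$.
\end{proof}

\begin{lemma}
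\label{lem:shell}
Let $\mu\in\calD_0$, and let $\varphi\in S(V_p,\Z)$ be $\Z_p^\times$-invariant with $\varphi(0)=0$. For large $k$ the product
\begin{gather*}
g_k(\xi)=\prod_v\langle v,\xi\rangle^{\mu(v)\varphi(p^kv)}
\end{gather*}
is homogeneous of degree $0$. There are $u_k\in\Z_p^\times$ such that $g_k/u_k\to1$ uniformly on every~$X_p^{\leq j}$.
\end{lemma}

\begin{proof}
The degree is $\mu(t^k\varphi)$, which vanishes for large $k$. Choose $b$ with $\supp\varphi\cap p^b\Lambda=\emptyset$, and let $l$ be so large that $\varphi$ is invariant under translation by $p^l\Lambda$. Then $C\cap\supp\varphi$ is covered by finitely many disjoint sets $B=\Z_p^\times w_B+p^l\Lambda$ with $w_B\in C\cap\supp\varphi$. The function $\varphi$ is constant on each $B$, and $|q|_p$ has a positive lower bound on the rest of $\supp\varphi$. So for $k\geq k(l)$ we have $\mu(t^k\one_B)=0$ for all $B$, and every $v$ that contributes to $g_k$ satisfies
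\begin{gather*}
p^kv\in u_v\,(w_B+p^l\Lambda)
\end{gather*}
for some $B$ and some $u_v\in\Z_p^\times$. On $X_p^{\leq j}$ we have $\ord_p\langle w_B,\xi\rangle\leq j+b$, and hence
\begin{gather*}
\langle v,\xi\rangle\in p^{-k}u_v\,\langle w_B,\xi\rangle\,\big(1+p^{l-j-b}\mathcal{O}_{\C_p}\big).
\end{gather*}
The factor $p^{-k}\langle w_B,\xi\rangle$ occurs in $g_k$ with total exponent $\varphi(w_B)\mu(t^k\one_B)=0$. Thus for all $j<l-b$, the function $g_k$ is congruent on $X_p^{\leq j}$ to the constant $\prod_vu_v^{\mu(v)\varphi(p^kv)}$ modulo $p^{l-j-b}$. We let $l$ tend to infinity with $k$, slowly enough that $k\geq k(l)$.
\end{proof}

\begin{proposition}
\label{prop:product}
There is a $\Gamma$-equivariant homomorphism $\Pi:\calD_0\to\calM^\times/\Q_p^\times$ with $\dv\Pi(\mu)=\dv\mu$.
\end{proposition}

\begin{proof}
For any lattice $L\subset V_p$ put
\begin{gather*}
f_{L,k}(\xi)=\prod_{v\in p^{-k}L}\langle v,\xi\rangle^{\mu(v)} .
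\end{gather*}
For large $k$ this has degree $\mu(t^k\one_L)=0$. Lemma~\ref{lem:shell} with $\varphi=\one_{p^{-1}L}-\one_L$ applies to $f_{L,k+1}/f_{L,k}$. Hence, after rescaling by elements of $\Z_p^\times$, the $f_{L,k}$ converge to a rigid meromorphic function with divisor $\dv\mu$. Its class $\Pi(\mu)$ modulo $\Q_p^\times$ does not depend on the rescaling. The same lemma with $\varphi=\one_{L'}-\one_L$ shows that it does not depend on $L$. This implies that $\Pi$ is equivariant, and it is clearly a homomorphism.
\end{proof}

\section{Homology of the isotropic cone}

We call an $R$-module \emph{small} if it is finitely generated and annihilated by a monic polynomial in $\Z[t]$. Since $R$ is noetherian, subquotients and extensions of small modules are small. By \cite{BS}, arithmetic and $p$-arithmetic subgroups of $G$ have finitely generated integral homology in each degree.

Put $G_p=G(\Q_p)$. Fix a hyperbolic plane in $V_p$ with isotropic basis $x,x^*$ and orthogonal complement $V'$. The stabilizers of $\Q_px$ and $\Q_px^*$ are opposite parabolic subgroups $MU$ and $M\bar U$, where $M=\Q_p^\times\times\SO(V')$. Let $a\in M$ be the central element which acts trivially on $V'$ and satisfies $ax=p^{-1}x$. Conjugation by $a$ acts on the vector groups $U$ and $\bar U$ as multiplication by $p^{-1}$ and $p$, respectively.

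The next lemma is a version of the usual description of Jacquet modules and parabolic induction by Hecke operators, compare \cite[Section 4]{Ca} and \cite{KS}.

\begin{lemma}
\label{lem:colim}
Let $M_0\subset M$ be a compact open subgroup, and put $H=M_0U$. Let $t$ act on $S(G_p/H,\Z)$ by $t\one_B=\one_{Ba}$. Then $H_j(\Gamma,S(G_p/H,\Z))$ is small for all $j$.
\end{lemma}

\begin{proof}
There are compact open subgroups $U_0\subset U$ and $\bar U_0\subset\bar U$ such that $K_0=\bar U_0M_0U_0$ is a group. For example, multiply $M_0$ by a deep principal congruence subgroup of an $M_0$-stable lattice $\Z_px\oplus L'\oplus\Z_px^*$. Write $K_k=a^kK_0a^{-k}=\bar U_kM_0U_k$. The groups $U_k$ exhaust $U$, and the groups $\bar U_k$ shrink to $1$. Consider the $G_p$-equivariant maps
\begin{align*}
\Z[G_p/K_k]&\to\Z[G_p/K_{k+1}], & gK_k&\mapsto\sum_{u\in\bar U_k/\bar U_{k+1}}guK_{k+1},\\
\iota_k:\Z[G_p/K_k]&\to S(G_p/H,\Z), & gK_k&\mapsto\one_{g\bar U_kH/H}.
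\end{align*}
They are well defined, since $\bar U_k/\bar U_{k+1}=K_k/(K_k\cap K_{k+1})$ and $\bar U_kH=K_kH$, and they are compatible. We claim that they identify $S(G_p/H,\Z)$ with $\varinjlim_k\Z[G_p/K_k]$.

Let $\Sigma\subset G_p$ be compact. For large $l$, the compact set $H\cap\bar U_0\Sigma^{-1}\Sigma\bar U_0$ lies in $M_0U_l$. If $g,g'\in\Sigma$ and the sets $g\bar U_lH$ and $g'\bar U_lH$ meet, it follows that $g^{-1}g'\in\bar U_lM_0U_l\bar U_l=K_l$. Thus distinct cosets $gK_l$ with $g\in\Sigma$ have images under $\iota_l$ with disjoint supports. Taking for $\Sigma$ the union of the cosets which occur in an element of $\Z[G_p/K_k]$, we obtain injectivity. For surjectivity, let $\Sigma$ map onto the support of a given function, and note that for large $l$ this function is constant on $g\bar U_lH$ for all $g\in\Sigma$. This proves the claim.

Right multiplication by $a^k$ identifies $G_p/K_k$ with $G_p/K_0$. All transition maps then become one endomorphism $T$ of $\Z[G_p/K_0]$, and $\iota_k$ becomes $t^{-k}\iota_0$. As homology commutes with direct limits, we get
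\begin{gather*}
H_j(\Gamma,S(G_p/H,\Z))=H_j(\Gamma,\Z[G_p/K_0])[T^{-1}],
\end{gather*}
with $t$ acting as $T$. The group $\Gamma$ has finitely many orbits on $G_p/K_0$, and the stabilizers are arithmetic groups. By Shapiro's lemma, $H_j(\Gamma,\Z[G_p/K_0])$ is a finitely generated abelian group. In particular, it is annihilated by a monic polynomial in $T$.
\end{proof}

\begin{proposition}
\label{prop:finite}
The $R$-module $H_j(\Gamma,W)$ is small for all $j$.
\end{proposition}

\begin{proof}
Evaluation at $0$ gives an exact sequence $0\to W^0\to W\to\Z\to0$, where $t$ acts trivially on $\Z$. So it suffices to consider $W^0$. By Witt's theorem, $g\mapsto gx$ identifies $W^0$ with $S(G_p/P^0,\Z)$, where $P^0=(\Z_p^\times\times\SO(V'))U$. Here $t$ corresponds to right translation by $a$.

The group $P^0$ acts through $\SO(V')$ on the barycentric subdivision of the Bruhat--Tits building of $\SO(V')$. The simplicial chain complex is a finite resolution of $\Z$ by finite sums of modules $\Z[P^0/M_0U]$, where $M_0$ is the product of $\Z_p^\times$ and the stabilizer of a simplex. Compact induction from $P^0$ to $G_p$ is exact, since $G_p\to G_p/P^0$ has a continuous section. We obtain a finite resolution of $W^0$ by finite sums of modules $S(G_p/M_0U,\Z)$. Its maps are composed of summation along discrete fibers and right translations by elements of $\SO(V')$, so they commute with $t$. The assertion follows from Lemma~\ref{lem:colim} and the long exact homology sequence.
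\end{proof}

\begin{corollary}
\label{cor:torsion}
The kernel of the natural map
\begin{gather*}
H^s(\Gamma,\Hom_R(W,\calG))\to\Hom_R(H_s(\Gamma,W),\calG)
\end{gather*}
is a torsion group.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:onto}, $F_\bullet\otimes_\Gamma W$ is a complex of free $R$-modules. This gives a spectral sequence
\begin{gather*}
\Ext^i_R(H_j(\Gamma,W),\calG)\Longrightarrow H^{i+j}(\Gamma,\Hom_R(W,\calG)).
\end{gather*}
It suffices to show that the terms with $i>0$ are torsion. Since $H_j(\Gamma,W)$ is finitely generated over $R$, their formation commutes with tensoring by $\Q$. Over the principal ideal domain $R\otimes\Q$, the module $H_j(\Gamma,W)\otimes\Q$ is a finite sum of cyclic modules $(R\otimes\Q)/(P)$. By Proposition~\ref{prop:finite} and Gauss' lemma, we may take each $P$ monic in $\Z[t]$. Such a polynomial acts surjectively on $\calG$, because a monic linear recursion can be solved in integers. Hence the higher $\Ext$ groups of these cyclic modules into $\calG\otimes\Q$ vanish.
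\end{proof}

\section{Theta series of \texorpdfstring{$p$}{p}-arithmetic cycles}

In this section functions and sequences are complex valued. The metaplectic group $\Mp_2(\A_f)$ acts on the holomorphic modular forms of weight $n/2$ and arbitrary congruence level. It acts on $S(V(\A_f))$ by the Weil representation for the standard additive character $\psi$, and this action commutes with $G(\A_f)$. We write $a_m(f)$ for the $m$-th Fourier coefficient of $f$. Let $\mathbf{n}(b)\in\Mp_2(\Q_p)$ be the upper triangular unipotent elements, and let $\mathbf{m}\in\Mp_2(\Q_p)$ be a lift of $\operatorname{diag}(p,p^{-1})$. On $S(V_p)$ we have
\begin{gather}
\label{eq:t}
t=\zeta\,p^{n/2}\,\mathbf{m}
\end{gather}
for a root of unity $\zeta$. We let $t$ act on modular forms by the same formula.

\begin{lemma}
\label{lem:eis}
Let $s$ be even. The right hand side of \eqref{eq:deg} is the same for all $k$ with $p^{2k}m\in\Z_p$. For every $\varphi\in S(V_p)$ there is a constant $b$ such that for large $k$ we have
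\begin{gather*}
a_m\big(t^kE(\varphi\otimes\Phi)\big)=\varphi(0)\,d(m,\Phi)+b\,p^{(n-2)k}.
\end{gather*}
\end{lemma}

\begin{proof}
Since $n/2>2$, the Eisenstein series converges absolutely. The map $E$ is $\Mp_2(\A_f)$-equivariant, and the coefficients of positive index are products of local densities, see \cite{BK,KY}. Thus $a_m(E(\varphi\otimes\Phi))$ is the product of a constant depending on $(m,\Phi)$ and
\begin{gather*}
\alpha(m,\varphi)=\lim_{i\to\infty}p^i\int_{q(v)\in m+p^i\Z_p}\varphi(v)\,dv.
\end{gather*}
A change of variables gives $\alpha(m,t^k\varphi)=p^{(n-2)k}\alpha(p^{2k}m,\varphi)$. If $\varphi(0)=0$, then $\alpha(\cdot,\varphi)$ is constant near $0$, because $q$ is a submersion away from the origin. This proves the formula for such $\varphi$. For $\varphi=\one_{\Lambda\smallsetminus p\Lambda}$ the density is constant on $p\Z_p$ by Hensel's lemma. Hence $e_{k+1}(m,\Phi)-e_k(m,\Phi)$ is a constant multiple of $p^{(n-2)k}$ in the range $p^{2k}m\in\Z_p$. This gives the first assertion and the formula for $\varphi=\one_\Lambda$. The general case follows by linearity.
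\end{proof}

\begin{lemma}
\label{lem:cusp}
Let $f$ be a cusp form of weight $n/2$. The germ of the sequence $(a_m(t^kf))_k$ is annihilated by a polynomial $P\in\C[t]$ with $P(1)\neq0$.
\end{lemma}

\begin{proof}
The form $f$ lies in a finite sum of irreducible admissible unitary representations of $\Mp_2(\Q_p)$. We may assume that it lies in a single one, say $\pi$. For $h\in\pi$ and $b\in\Q_p$, the expression
\begin{gather*}
a_m\big(t^k(\mathbf{n}(b)h-h)\big)=\big(\psi_p(mbp^{2k})-1\big)\,a_m(t^kh)
\end{gather*}
vanishes for large $k$. So the germ only depends on the image of $f$ in the Jacquet module of $\pi$, which is finite dimensional. Let $P$ be the characteristic polynomial of $t$ on this module.

If $P(1)=0$, then by \eqref{eq:t} the element $\mathbf{m}$ has an eigenvalue of absolute value $p^{-n/2}$ there. By Frobenius reciprocity, $\pi$ embeds into the normalized induction of $\chi|\cdot|^\sigma$ with $\chi$ unitary and $\sigma=n/2-1$. For $\sigma>1$ these principal series of $\operatorname{SL}_2(\Q_p)$ and of its double cover are irreducible and not unitary, see \cite{Ca,Gel}. Since $n\geq5$, this is a contradiction.
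\end{proof}

We now apply the construction of Kudla and Millson to cycles for $\Gamma$. Let $\Omega$ be the Mathai--Quillen Thom form of the tautological bundle on $X_\infty$. It is closed and $G(\R)^0$-invariant, and it has integral $1$ and Gaussian decay along the fibers. By \cite{Br}, for the appropriate scaling of the metric, $e^{-2\pi q(v)}\sigma_v^*\Omega$ is a non-zero constant multiple of the Kudla--Millson Schwartz form, which has weight $n/2$ for the Weil representation \cite{KM1,KM2}. Therefore, for $c\in F_s$ and $\varphi\in S(V(\A_f))$, the series
\begin{gather*}
\theta_c(\tau,\varphi)=\sum_{v\in V}\varphi(v)\Big(\int_c\sigma_{\sqrt{y}\,v}^*\Omega\Big)e^{2\pi iq(v)\tau},\qquad y=\operatorname{Im}\tau,
\end{gather*}
transforms like a modular form of weight $n/2$, and the map $\varphi\mapsto\theta_c(\cdot,\varphi)$ is $\Mp_2(\A_f)$-equivariant. Put $\epsilon(c)=\int_c\sigma_0^*\Omega$. This integral of the Euler form vanishes if $s$ is odd.

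\begin{lemma}
\label{lem:theta}
Let $\sum_ic_i\otimes\varphi_i$ be a cycle in $F_s\otimes_\Gamma S(V_p)$, and let $\Phi\in S(V(\A^p))$ be $\Gamma$-invariant. Then $\theta=\sum_i\theta_{c_i}(\cdot,\varphi_i\otimes\Phi)$ is a holomorphic modular form, and for $m>0$ we have
\begin{gather}
\label{eq:coef}
a_m(\theta)=\sum_i\sum_{q(v)=m}\varphi_i(v)\,\Phi(v)\,(\Delta_{v,\infty}\cdot c_i).
\end{gather}
If $s$ is odd, $\theta$ is a cusp form. If $s$ is even, $\theta-E(\varphi\otimes\Phi)$ is a cusp form, where $\varphi=\sum_i\epsilon(c_i)\varphi_i$.
\end{lemma}

\begin{proof}
For $m\in\Q$, the coefficient of $e^{2\pi im\tau}$ in $\theta$ is
\begin{gather*}
A_m(y)=\sum_i\sum_{q(v)=m}\varphi_i(v)\,\Phi(v)\int_{c_i}\sigma_{\sqrt y\,v}^*\Omega .
\end{gather*}
Let $\Omega'$ be the contraction of $\Omega$ with the radial vector field. Cartan's formula gives $2y\,\partial_y\,\sigma_{\sqrt y\,v}^*\Omega=d\,\sigma_{\sqrt y\,v}^*\Omega'$. By Stokes' theorem, $2yA_m'(y)$ is the value at $\sum_i\partial c_i\otimes\varphi_i$ of the functional
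\begin{gather*}
c\otimes\varphi\mapsto\sum_{q(v)=m}\varphi(v)\,\Phi(v)\int_c\sigma_{\sqrt y\,v}^*\Omega'.
\end{gather*}
This functional is $\Gamma$-invariant, so the value is $0$. We may therefore compute $A_m$ by letting $y\to\infty$.

The contributing vectors lie in a lattice. As $q(v)$ is fixed, outside a finite set of them $|\sigma_v|$ is bounded below on the $c_i$ by a positive multiple of a Euclidean norm of $v$. Hence we may take the limit term by term. If $v\neq0$ and $q(v)\leq0$, then $\sigma_v$ has no zero, and the limit is $0$. If $q(v)>0$, then $\sigma_v$ has no zero on $\partial c_i$, and the integral of the Thom form tends to $\Delta_{v,\infty}\cdot c_i$. This proves \eqref{eq:coef}. It also shows that $A_m=0$ for $m<0$, and that $A_0=\sum_i\epsilon(c_i)\varphi_i(0)\Phi(0)$.

The action of $\Mp_2(\A_f)$ on the $\varphi_i$ and on $\Phi$ preserves the hypotheses of the lemma. So the same formulas hold for all translates of $\theta$. Hence $\theta$ is holomorphic at every cusp. Its constant terms vanish if $s$ is odd, and they agree with those of $E(\varphi\otimes\Phi)$ if $s$ is even.
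\end{proof}

\begin{proposition}
\label{prop:pairing}
Assume that $z\in H_s(\Gamma,W)$ is annihilated by a power of $t-1$. Then there is a number $\epsilon(z)$ such that for all $m$ and $\Phi$ the germ $(\mu_{m,\Phi},z)$ is constant with value $\epsilon(z)\,d(m,\Phi)$.
\end{proposition}

\begin{proof}
Lift a cycle representing $z$ to $F_s\otimes_\Gamma S(V_p)$. Write the boundary of the lift in a $\Z[\Gamma]$-basis of $F_{s-1}$. Its finitely many coefficients vanish on $C$, and hence on $q^{-1}(p^l\Z_p)$ for some $l$. Multiplying the lift by the characteristic function of this $\Gamma$-invariant set, we obtain a cycle $\sum_ic_i\otimes\varphi_i$ which still lifts $z$. Let $\theta$ be as in Lemma~\ref{lem:theta}, and put $\epsilon(z)=\sum_i\epsilon(c_i)\varphi_i(0)$.

Formula \eqref{eq:coef} for the cycles $\sum_ic_i\otimes t^k\varphi_i$ shows that $(\mu_{m,\Phi},z)$ is the germ of $(a_m(t^k\theta))_k$. By Lemmas~\ref{lem:eis} and \ref{lem:theta}, there are a constant $b$ and a cusp form $f$ such that for large $k$ we have
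\begin{gather*}
a_m(t^k\theta)-\epsilon(z)\,d(m,\Phi)=b\,p^{(n-2)k}+a_m(t^kf).
\end{gather*}
The germ of the left hand side is annihilated by a power of $t-1$. By Lemma~\ref{lem:cusp}, the germ of the right hand side is annihilated by a polynomial coprime to $t-1$. Hence both vanish.
\end{proof}

\section{The obstruction from constant functions}

Put $\tilde G=\Spin(V)$. We let $\Gamma'$ run through the torsion-free $p$-arithmetic congruence subgroups of $\tilde G(\Q)$, which we identify with their images in $G(\Q)$. Let $\rho$ be the Witt index of $V_p$. Since $\Lambda$ is self-dual and $n\geq5$, we have $\rho\geq2$.

We use the following result of Blasius, Franke, and Grunewald \cite{BFG}; for definite $V$ see \cite[Chapter XIII]{BW}. The space $H^j(\Gamma',\C)$ is spanned by the classes of $\tilde G(\R)$-invariant differential forms on $X_\infty$ and by copies of $H^{j-\rho}(\mathfrak{g},K_\infty;\pi_\infty)$, where $\pi$ runs through cuspidal automorphic representations of $\tilde G$ whose component at $p$ is the Steinberg representation. If $r\geq s>0$, such a $\pi_\infty$ is non-trivial by strong approximation, so its cohomology vanishes in degrees below the real rank $s$ by \cite[Chapter V, \S3]{BW}. Since $s+1-\rho<s$, we conclude for all $r\geq s\geq 0$ that
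\begin{gather}
\label{eq:stable}
H^{s+1}(\Gamma',\C)\text{ is spanned by classes of invariant forms.}
\end{gather}

\begin{proposition}
\label{prop:constants}
Assume that $r\geq s$. Every $D$ as in Theorem~\ref{thm:main} vanishes in $\CH(\Gamma)$.
\end{proposition}

\begin{proof}
Corestriction shows that restriction to a subgroup of finite index is injective on $\CH$. So it suffices to prove that $D$ vanishes in $\varinjlim_{\Gamma'}\CH(\Gamma')$. By Theorem~\ref{thm:main}(i), its class lies in the subspace
\begin{gather*}
B=\varinjlim_{\Gamma'}\Big(\dv H^s(\Gamma',\calM^\times/\Q_p^\times)\big/\dv H^s(\Gamma',\calM^\times)\Big)\otimes\Q .
\end{gather*}
By the long exact cohomology sequence, the $\tilde G(\Q)$-module $B$ is a subquotient of
\begin{gather*}
\varinjlim_{\Gamma'}H^{s+1}(\Gamma',\Q_p^\times)\otimes\Q=\varinjlim_{\Gamma'}H^{s+1}(\Gamma',\Q)\otimes\Q_p^\times .
\end{gather*}
If $s$ is even, there is no invariant form of odd degree, since $-1\in\SO(s)$ acts by $-1$ on the tangent space of $X_\infty$. Then $B=0$ by \eqref{eq:stable}.

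Now let $s$ be odd, and fix $m$ and a linear form $\lambda:B\to\Q$. By \eqref{eq:stable}, the group $\tilde G(\Q)$ acts trivially on $B$. Every $\Phi\in S(V(\A^p),\Z)$ is invariant under some $\Gamma'$, and $D_{m,\Phi}$ has degree $0$. Hence $\kappa(\Phi)=\lambda([D_{m,\Phi}])$ defines a $\tilde G(\Q)$-invariant distribution on $V(\A^p)$. By strong approximation it is invariant under $\tilde G(\A^p)$. It only depends on the restriction of $\Phi$ to $Y=\{v\in V(\A^p):q(v)=m\}$.

The set $Y$ is a homogeneous space under $\tilde G(\A^p)$ with unimodular stabilizer. This follows from Witt's theorem, the surjectivity of the local spinor norm in dimension at least $3$, and their analogues for self-dual lattices. Consequently $\kappa$ is a scalar multiple of a positive measure on $Y$. But \eqref{eq:sign} shows that $\kappa$ vanishes on all even functions. Thus $\kappa=0$. Since $\lambda$ was arbitrary, every $D_{m,\Phi}$ vanishes in $B$.
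\end{proof}

\begin{remark}
\label{rem:orbits}
In \cite{DGL} the cocycle \eqref{eq:KM} is also formed with a sum over a single $\Gamma$-orbit of vectors of positive norm. For $r\geq2$ this gives nothing new. In fact, write $\Gamma'=\tilde G(\Q)\cap K$ with $K\subset\tilde G(\A^p)$ compact open, and let $v,v'\in V$ with $q(v)>0$ and $v'\in Kv$. The groups $\SO(v^\perp)$ and $\SO(V)$ have the same rational spinor norms, so $v'=gv$ for some $g\in\tilde G(\Q)$. Since $v^\perp$ is isotropic at $p$, strong approximation for $\Spin(v^\perp)$ allows us to take $g\in K$. Hence $\Gamma'v=V\cap Kv$. It follows that every $\Gamma$-orbit is cut out on its quadric by its closure in $V(\A^p)$, which is compact and open in the adelic quadric. It is therefore cut out by a $\Gamma$-invariant $\Phi$.
\end{remark}

\section{Intersection with compact flats}

\begin{proposition}
\label{prop:flats}
Under the assumptions of Corollary~\ref{cor:rank}, the group of Kudla--Millson divisors has infinite rank.
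\end{proposition}

\begin{proof}
By assumption there is a $\Gamma$-invariant $\Phi$ for which $\Phi^+(v)=\Phi(v)+(-1)^s\Phi(-v)$ is not identically zero.

Choose a maximal $\Q$-torus $T\subset G$ which has real rank $s$ and is anisotropic at some finite prime. This is possible by weak approximation for maximal tori, see \cite[Theorem 6.21 and \S7.1]{PR}. The split part of $T_\R$ determines an orthogonal decomposition $V\otimes\R=H_1\oplus\dots\oplus H_s\oplus V_0$ into hyperbolic planes and a positive definite space. The sums of negative lines in the $H_i$ form a flat $\calF\cong\R^s$ in $X_\infty$. Let $A\subset\Gamma\cap T(\R)^0$ be a torsion-free arithmetic subgroup of $T$ which stabilizes $\Lambda$. Since $T$ is anisotropic over $\Q$, the group $A$ acts freely and cocompactly on $\calF$. For $s=0$, the flat is a point and $A$ is trivial.

Call $v\in V$ \emph{good} if $q(v)>0$, $\Phi^+(v)\neq0$, and the projections of $v$ to all $H_i$ have positive norm. For good $v$, each $H_i$ contains exactly one negative line orthogonal to $v$, and $\Delta_{v,\infty}$ meets $\calF$ transversally in a single point. In particular, the line $\Q v$ has trivial stabilizer in $A$. The divisors $\Delta_{\gamma v,p}$ for $\gamma\in A$ all meet one affinoid $X_p^{\leq j}$, since these affinoids are $A$-stable. Hence the sum of their multiplicities defines an $A$-invariant homomorphism $\Div\to\Z$. We obtain a homomorphism
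\begin{gather*}
\lambda_v:H^s(\Gamma,\Div)\to H^s(A,\Z)\to\Z,
\end{gather*}
where the second map is evaluation on the fundamental class of $A\backslash\calF$. Unfolding \eqref{eq:KM}, we find
\begin{gather*}
\lambda_v(D_{m,\Phi})=\sum_{u\in\Q^\times,\;u^2q(v)=m}\Phi(uv)\,(\Delta_{uv,\infty}\cdot\calF).
\end{gather*}
This vanishes if $m/q(v)$ is not a square, and it equals $\pm\Phi^+(v)\neq0$ for $m=q(v)$. Consequently, the classes $D_{q(v),\Phi}$ are linearly independent when $v$ runs through good vectors whose norms lie in distinct square classes.

The conditions which define good vectors describe a non-empty open subset of $(V\otimes\R)\times V(\A^p)$. For every sufficiently large prime $\ell$, this remains true if we add the condition $\ord_\ell q(v)=1$. Since $V$ is dense in $(V\otimes\R)\times V(\A^p)$, the norms of good vectors represent infinitely many square classes.
\end{proof}

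\end{document}
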